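# Prime quadratic twists of rank one, and a quadratic large sieve without loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that every elliptic curve over $\mathbb Q$ has infinitely many quadratic twists of prime conductor with analytic and algebraic rank one. This follows from an asymptotic formula for the first moment of $L'(\tfrac12,f\otimes\chi_p)$ over primes $p$. The main new tool is the quadratic large sieve on dyadic ranges with Heath-Brown's factor $(MN)^\varepsilon$ removed.

**Notation.** We write $m\sim M$ for $M<m\le 2M$. A star on a sum restricts it to positive squarefree integers. The letters $p,\ell$ denote primes, $\tau$ is the divisor function, and $(\frac mn)$ is the Jacobi symbol.

## 1. Introduction

### Previous results

Let $E/\mathbb Q$ be an elliptic curve. Silverman conjectured that $E^{(p)}$ or $E^{(-p)}$ has positive rank for a positive proportion of primes $p$, and likewise for rank zero (see [KL, Conjecture 1.1]). This is known for special curves, by work of Ono–Skinner [OS], Coates–Li–Tian–Zhai [CLTZ], Kriz–Li [KL] and others. For a general curve, to my knowledge, even the existence of infinitely many such primes was open.

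The results known for general curves concern other sets of twists.

- Bump–Friedberg–Hoffstein [BFH] and Murty–Murty [MM] found infinitely many twists of analytic rank one.
- Hoffstein–Luo [HL] found infinitely many twists of rank zero with a bounded number of prime factors.
- In 2026, Hamdar–Sabuncu [HS] and Huang–Wei [HW] obtained rank one twists by sums of two squares, under conditions on the conductor and root number. See also Wei–Zhai [WZ].
- A proof of Goldfeld's conjecture has been announced [O]. It is a density statement, and the primes have density zero.

Prime twists have also been studied under GRH, for example in [GZ, DL]. None of the results just listed is used in our analytic arguments.

### New results

Let $f$ be a holomorphic newform of even weight $\kappa$ on $\Gamma_0(N_f)$, with root number $\epsilon_f$ and normalised eigenvalues $|\lambda(n)|\le\tau(n)$. Fix a positive multiple $Q$ of $8N_f$ and a positive integer $a$ coprime to $Q$. For $p\equiv a\pmod Q$ put $\chi_p=(\frac{\cdot}{p})$ and

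$$F_p(s)=p^s\gamma(s)L(\tfrac12+s,f\otimes\chi_p),\qquad \gamma(s)=\Big(\frac{\sqrt{N_f}}{2\pi}\Big)^s\frac{\Gamma(s+\kappa/2)}{\Gamma(\kappa/2)}.$$

Then $F_p$ is entire and $F_p(s)=\epsilon F_p(-s)$, where $\epsilon=\epsilon_f\big(\frac{-N_f}{a}\big)$. When $\epsilon=-1$ we have $F_p'(0)=L'(\frac12,f\otimes\chi_p)$.

**Theorem 1.** *Let $r\ge1$ be an integer with $(-1)^r=\epsilon$. As $X\to\infty$,*

$$\sum_{\substack{p\sim X\\ p\equiv a\,(Q)}}(\log p)F_p^{(r)}(0)=\frac{2c}{\varphi(Q)}X(\log X)^r+O\Big(X(\log X)^{r-1}+X(\log X)^{1/2}(\log\log X)^{r+1/2}\Big),$$

*where*

$$c=\frac{L^{(Q)}(1,\mathrm{sym}^2f)}{\zeta^{(Q)}(2)}\prod_{\ell\mid Q}\sum_{j\ge0}\frac{\lambda(\ell^j)}{\ell^{j/2}}\Big(\frac \ell a\Big)^j>0.$$

*The superscript $(Q)$ removes the Euler factors at primes dividing $Q$. Moreover, $F_p^{(r)}(0)\ne0$ for $\gg X/(\log X)^3$ of these primes. Implied constants depend on $f,Q,r$.*

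So every class with $\epsilon=-1$ contains infinitely many primes for which the twist has analytic rank exactly one. Every class with $\epsilon=1$ contains infinitely many for which the analytic rank is at most two.

**Corollary 2.** *Let $E/\mathbb Q$ be any elliptic curve, with conductor $N_E$ and root number $\epsilon_E$. For large $X$, there are $\gg_E X/(\log X)^3$ primes $p\le X$ such that $E^{(-\epsilon_Ep)}$ has analytic rank one, Mordell–Weil rank one, and finite Tate–Shafarevich group.*

*Proof.* By modularity, $E$ corresponds to a newform $f$. Take $Q=8N_E$ and $a\equiv-\epsilon_E\pmod Q$. Then $\chi_p$ is the character of $\mathbb Q(\sqrt{-\epsilon_Ep})$, and $\epsilon=-1$. Apply Theorem 1 with $r=1$. By Gross–Zagier and Kolyvagin, analytic rank one implies the other two assertions. ∎

The second theorem is the main tool. Heath-Brown [HB] proved the quadratic large sieve with constant $(MN)^\varepsilon(M+N)$. As far as I know, bounds losing at most a power of the logarithm were available in only two situations: when one range exceeds roughly the square of the other, or for special coefficients (Li [Li], Shen–Stucky [SS]).

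**Theorem 3.** *Let $M,N\ge\frac12$, and let $(a_n)$ be complex numbers supported on odd squarefree $n\sim N$. With absolute implied constants:*

*(a)* $\displaystyle\quad\sum_{m\sim M}^{*}\Big|\sum_n a_n\Big(\frac mn\Big)\Big|^2\ll (M+N)\sum_n|a_n|^2.$

*(b) If $(a_n)$ is supported on primes, the same bound holds for the sum over all squarefree $m\le M$.*

I do not obtain a positive proportion of primes, nor rank zero. For $r=0$, the error term in this method exceeds the main term.

### Method

We use the central idea of Shen [Sh], who follows Soundararajan–Young [SY]. Cut the approximate functional equation at $U=X/(\log X)^B$. Evaluate the short part $A_U$ asymptotically, and control the remainder $B_U$ by a mean square bound and Cauchy–Schwarz. This splitting is also used in [HS].

Over the primes there are two obstacles. Poisson summation is not available for $A_U$. Also, Cauchy–Schwarz costs $(\log X)^{1/2}$ against a main term of size $\log X$, so the mean square bound for $B_U$ cannot lose even one logarithm. Theorem 3(a) overcomes the first obstacle, and Theorem 3(b) overcomes the second.

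## 2. Proof of Theorem 3

We construct an exact orthogonality relation built from positive semidefinite matrices and a positive weight.

Let $\delta>0$ be a small absolute constant, chosen in §2.4. By splitting $(a_n)$ into $O(1/\delta)$ pieces and changing $N$ by a factor of at most 2, we may assume the following. The support lies in a set $\mathcal N\subset[N,Ne^\delta]$ of odd squarefree integers, all congruent modulo 4. In case (b), $\mathcal N$ consists of primes.

For a real symmetric matrix $b$ indexed by $\mathcal N$, write

$$b[\mathbf a,\mathbf a']=\sum_{n,n'}b(n,n')a_n\overline{a'_{n'}},\qquad b[\mathbf a]=b[\mathbf a,\mathbf a].$$

### 2.1. A Dirichlet series with positive semidefinite coefficients

For $n,n'\in\mathcal N$ put $d=(n,n')$ and $q=nn'/d^2$. Then $q$ is squarefree, coprime to $d$, and $q\equiv1\pmod 4$. Hence $\chi=(\frac\cdot q)$ is an even primitive character, and it is trivial exactly when $n=n'$. Define

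$$Z(w;n,n')=L(w,\chi)\prod_{p\mid d}\big(1-\chi(p)p^{-w}+p^{1-2w}\big).$$

This is Zagier's $L$-function of discriminant $nn'$ [Z]. Its completion is

$$Z^*(w;n,n'):=\Big(\frac{nn'}\pi\Big)^{w/2}\Gamma(\tfrac w2)Z(w;n,n')=\Big(\frac q\pi\Big)^{w/2}\Gamma(\tfrac w2)L(w,\chi)\prod_{p\mid d}\big(p^w-\chi(p)+p^{1-w}\big).$$

The last expression shows that $Z^*$ is invariant under $w\mapsto1-w$. It is entire if $n\ne n'$. If $n=n'$, its only poles are simple poles at $1$ and $0$, with residues $n$ and $-n$.

**Lemma 4.** *Define $b_m(n,n')$ by the absolutely convergent series*

$$Z(w;n,n')\frac{\zeta(1+2w)}{\zeta(2w)}=\sum_{m\ge1}\frac{b_m(n,n')}{m^w}\qquad(\Re w>1).$$

*Every matrix $b_m$ is positive semidefinite. If $m$ is squarefree and $k$ is coprime to every element of $\mathcal N$, then*

$$b_{mk^2}[\mathbf a]=\frac1k\Big|\sum_na_n\Big(\frac mn\Big)\Big|^2.\tag{1}$$

*Proof.* Fix a prime $p$ and put $x=p^{-w}$. Let $u=(\frac pn)$ and $e=1_{p\mid n}$. Let $v=(\frac{p}{n/p})$ if $p\mid n$, and $v=0$ otherwise. Define $u',e',v'$ in the same way from $n'$.

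The Euler factor of $Z(w;n,n')/\zeta(2w)$ at $p$ equals

- $1+uu'x$, if $p\nmid nn'$;
- $1-x^2$, if $p$ divides exactly one of $n,n'$;
- $(1-x^2)\big(1+\frac{px^2}{1-vv'x}\big)=1+(p-1)x^2+pvv'x^3$, if $p$ divides both.

In all three cases it equals

$$1+uu'x+\big((p+1)ee'-e-e'\big)x^2+pvv'x^3.$$

Multiplying by the Euler factor $(1-x^2/p)^{-1}$ of $\zeta(1+2w)$ gives

$$1+\frac{uu'x+\big(p(e-\frac1p)(e'-\frac1p)+ee'\big)x^2+pvv'x^3}{1-x^2/p}.\tag{2}$$

Each coefficient of this power series in $x$ is a nonnegative combination of matrices $g(n)g(n')$ with $g$ real. That property is preserved by entrywise products, so every $b_m$ is positive semidefinite.

The coefficient of $x$ in (2) is $uu'$. If $p$ divides no element of $\mathcal N$, then (2) equals $(1+uu'x)/(1-x^2/p)$. These two facts give (1). ∎

### 2.2. An antisymmetric test function

Let $\xi(s)=\frac12s(s-1)\pi^{-s/2}\Gamma(\frac s2)\zeta(s)$. Put

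$$K(x)=\frac{x}{(1+x)^3},\qquad \widetilde K(w)=\int_0^\infty K(x)x^{w-1}dx=\tfrac12\Gamma(1+w)\Gamma(2-w).$$

With $R=M/N$ and $h(w)=\xi(1+2w)\Gamma(\frac{1+w}2)$, define

$$H(w)=(2w-1)\,h(w)\,h(1-w)\,\widetilde K(w)\,(R^w+R^{1-w}).$$

This function is holomorphic for $-1<\Re w<2$ and decays exponentially on vertical lines. It satisfies $H(1-w)=-H(w)$, and $H(1)=c_0(R+1)$ for an absolute constant $c_0>0$.

Move the line of integration of $Z^*H$ from $\Re w=\frac32$ to $\Re w=-\frac12$. By antisymmetry, the new integral is the negative of the old one. The residues sum to $2nH(1)1_{n=n'}$. Therefore

$$\frac1{2\pi i}\int_{(3/2)}Z^*(w;n,n')H(w)\,dw=c_0(R+1)\,n\,1_{n=n'}.\tag{3}$$

### 2.3. The resulting weight is positive

We have the three identities

$$\xi(1+2w)=2w\,\pi^{-1/2-w}\Gamma(\tfrac32+w)\zeta(1+2w),$$

$$\xi(2w)=w(2w-1)\pi^{-w}\Gamma(w)\zeta(2w),\qquad \Gamma(\tfrac w2)\Gamma(\tfrac{1+w}2)=2^{1-w}\sqrt\pi\,\Gamma(w).$$

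They show that the integrand in (3) is

$$(nn')^{w/2}\Big(\sum_m\frac{b_m(n,n')}{m^w}\Big)G(w)\widetilde K(w)(R^w+R^{1-w}),\tag{4}$$

where

$$G(w)=4(2\sqrt\pi)^{-w}\,\xi(2w)\,\xi(3-2w)\,\Gamma(\tfrac32+w)\,\Gamma(1-\tfrac w2).$$

On $\Re w=\frac32$, each factor of $G$ is an absolutely convergent integral of $y^w$ against a nonzero positive measure on $(0,\infty)$. For the exponential factor the measure is a point mass. For the gamma factors, use Euler's integral. For the $\xi$ factors, use Riemann's formula [T, §10.1]

$$\xi(s)=\int_{-\infty}^\infty\Phi(|t|)e^{(s-1/2)t}dt,\qquad \Phi(t)=\sum_{j\ge1}\big(4\pi^2j^4e^{9t/2}-6\pi j^2e^{5t/2}\big)e^{-\pi j^2e^{2t}},$$

in which every term of $\Phi(t)$ is positive for $t\ge0$.

Taking the multiplicative convolution of these measures, we get $G(w)=\int y^w\,d\nu(y)$ for a fixed nonzero positive measure $\nu$. Set

$$W_0(x)=\int K(x/y)\,d\nu(y)=\frac1{2\pi i}\int_{(3/2)}G(w)\widetilde K(w)x^{-w}dw,$$

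$$W(x)=W_0\Big(\frac{x}{NR}\Big)+R\,W_0\Big(\frac{xR}{N}\Big).$$

The function $W_0$ is continuous, strictly positive, and $O(x^{-3/2})$. Put $t_n=\log(n/N)\in[0,\delta]$. Integrating (4) term by term turns (3) into the exact relation

$$\sum_{m\ge1}b_m(n,n')\,W\big(me^{-(t_n+t_{n'})/2}\big)=c_0(R+1)\,n\,1_{n=n'}.\tag{5}$$

### 2.4. Removing the dependence of the weight on $n,n'$

For $x>0$ and complex $|z|\le\frac32$, we have $|1+xe^z|\ge\Re(1+xe^z)\gg1+x$. Hence $|K(xe^z)|\le C_0K(x)$ with $C_0$ absolute. Since $\nu$ is positive, $W(xe^z)$ extends holomorphically to $|z|<\frac32$ and satisfies $|W(xe^z)|\le C_0W(x)$ there. Cauchy's estimates on $|t|=|t'|=1$ give

$$W\big(me^{-(t+t')/2}\big)=\sum_{i,j\ge0}c_{ij}(m)\,t^i\,t'^j,\qquad c_{00}(m)=W(m),\quad |c_{ij}(m)|\le C_0W(m).$$

Let $T=\sum_mW(m)b_m$. The series converges absolutely, so $T$ is a positive semidefinite matrix with finite operator norm $\|T\|$. Put $\mathbf a^{(i)}=(t_n^ia_n)_n$, so that $\|\mathbf a^{(i)}\|\le\delta^i\|\mathbf a\|$. By Lemma 4 and Cauchy–Schwarz,

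$$\Big|\sum_mc_{ij}(m)b_m[\mathbf a^{(i)},\mathbf a^{(j)}]\Big|\le C_0\sum_mW(m)\,b_m[\mathbf a^{(i)}]^{1/2}\,b_m[\mathbf a^{(j)}]^{1/2}\le C_0\delta^{i+j}\|T\|\,\|\mathbf a\|^2.$$

Multiply (5) by $a_n\overline{a_{n'}}$, sum over $n,n'$, and isolate the term $i=j=0$. For every unit vector $\mathbf a$ this gives

$$T[\mathbf a]\le c_0(R+1)Ne^\delta+C_0\big((1-\delta)^{-2}-1\big)\|T\|.$$

Choose $\delta$ so that the coefficient of $\|T\|$ is at most $\frac12$. Taking the supremum over $\mathbf a$ yields $\|T\|\ll(R+1)N=M+N$.

For $M\le m\le16M$ we have $W(m)\ge W_0(m/M)\gg1$. By positivity,

$$\sum_{M\le m\le16M}b_m[\mathbf a]\ll(M+N)\|\mathbf a\|^2.\tag{6}$$

**Part (a).** Keep only the squarefree $m\sim M$ in (6), and use (1) with $k=1$.

**Part (b).** The range $N<m\le M$ contributes $O((M+N)\|\mathbf a\|^2)$, by (a) applied to the blocks $m\sim2^jN$. It remains to treat $m\le N$. This is trivial if $N\le16$, so suppose $N>16$.

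For each squarefree $m\le N$, consider the integers $k$ with $\sqrt{N/m}\le k\le4\sqrt{N/m}$. They satisfy $N\le mk^2\le16N$ and $\sum_k1/k\ge\frac12$. Since $k<N$, they are coprime to all the primes in $\mathcal N$. Distinct pairs $(m,k)$ give distinct integers $mk^2$. So (1), together with (6) for $M=N$, gives

$$\sum_{m\le N}^*\Big|\sum_na_n\Big(\frac mn\Big)\Big|^2\le2\sum_{N\le j\le16N}b_j[\mathbf a]\ll N\|\mathbf a\|^2.\qquad∎$$

## 3. Real character sums over primes

In this section, $C$ denotes an absolute constant that may change from line to line.

**Lemma 5.** *If $Y\ge1$ and $|c_n|\le\tau(n)^3$, then*

$$\sum_{m\sim M}^*\Big|\sum_{n\le Y,\ n\text{ odd}}c_n\Big(\frac mn\Big)\Big|^2\ll(M+Y)\,Y(\log 2Y)^C.$$

*Proof.* Write $n=k^2n_1$ with $n_1$ squarefree, so that $(\frac mn)=1_{(m,k)=1}(\frac m{n_1})$. Fix $k$ and a dyadic range of $n_1$. By Theorem 3(a), this part has $\ell^2$-norm in $m$

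$$\ll(M+Y)^{1/2}\,\tau(k^2)^3\,k^{-1}Y^{1/2}(\log2Y)^C.$$

Sum over the dyadic ranges and over $k\le\sqrt Y$ by the triangle inequality. ∎

From now on, $\sum^\flat$ runs over positive squarefree integers coprime to $Q$. Put $\mathcal L=\log X$ and

$$\theta_m(y)=\sum_{p\le y,\ p\equiv a\,(Q)}\Big(\frac mp\Big)\log p.$$

**Proposition 6.** *For every $A>0$ there is $B>0$ such that, with $U=X\mathcal L^{-B}$ and uniformly for $X\le y\le2X$,*

$$\sum_{1<m\le U}^\flat\frac{\tau(m)}{\sqrt m}|\theta_m(y)|\ll_{A,Q}X\mathcal L^{-A}.$$

The proof combines Vaughan's identity with the quadratic large sieve, as in Baluyot–Pratt [BP]. Theorem 3 is what allows $U$ to be so close to $X$.

*Proof.* Put $z=\mathcal L^{B/3}$, so that $U=X/z^3$. Detect the congruence with characters $\psi$ modulo $Q$, and include the prime powers. The prime powers contribute $O(\sqrt{XU}\,\mathcal L)$ in total, which is acceptable for large $B$. It therefore suffices to prove the bound with $\theta_m(y)$ replaced by

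$$\Psi_m=\sum_{n\le y,\ n\text{ odd}}\Lambda(n)\psi(n)\Big(\frac mn\Big).$$

Here $m>1$ is squarefree and coprime to $Q$. By reciprocity, $n\mapsto\psi(n)(\frac mn)$ is a nonprincipal character modulo $Qm$. The Siegel–Walfisz theorem handles $m\le z$.

Now consider a block $m\sim M$ with $z\le M\le U$. Use Vaughan's identity

$$\Lambda=\Lambda_{\le z}+\mu_{\le z}*\log-\mu_{\le z}*\Lambda_{\le z}*1+\Lambda_{>z}*(\mu_{>z}*1).$$

By Pólya–Vinogradov, the first three terms contribute $O(z^2\sqrt M\mathcal L^2)$ to $\Psi_m$. Their weighted sum over the block is $O(z^2M\mathcal L^3)=O(X\mathcal L^3/z)$.

Split the last term into $O(\mathcal L^2)$ ranges $n_1\sim N_1$, $n_2\sim N_2$, with $N_1,N_2\ge z$ and $N_1N_2\le2X$. To remove the condition $n_1n_2\le y$, write

$$1_{n\le y}=\int_{\mathbb R}g(t)n^{it}dt\quad(n\in\mathbb N),\qquad \int_{\mathbb R}|g|\ll\mathcal L.$$

This is Fourier inversion for the even trapezoid that equals 1 on $[0,\log\lfloor y\rfloor]$ and vanishes beyond $\log(\lfloor y\rfloor+1)$. Its transform is $O(\min(\mathcal L,|t|^{-1},Xt^{-2}))$.

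We are left with products $S_1(m)S_2(m)$, where

$$S_i(m)=\sum_{n\sim N_i,\ n\text{ odd}}c_i(n)\Big(\frac mn\Big),\qquad c_i(n)\ll\mathcal L\,\tau(n),$$

and the $c_i(n)$ do not depend on $m$. By symmetry assume $N_1\le N_2$. Then $N_1\ll X^{1/2}$ and $N_2\ll X/z$.

Apply Hölder's inequality with exponents $4,4,2$. Then apply Lemma 5 to $S_1^2$ and to $S_2$, noting that $\tau*\tau\le\tau^3$. This gives

$$\begin{aligned}\sum^\flat_{m\sim M}\frac{\tau(m)}{\sqrt m}|S_1S_2|&\ll\mathcal L^CM^{-1/4}\big((M+N_1^2)N_1^2\big)^{1/4}\big((M+N_2)N_2\big)^{1/2}\\&\ll\mathcal L^CX^{1/2}\big(M^{1/2}+N_2^{1/2}+N_1^{1/2}M^{1/4}+X^{1/2}M^{-1/4}\big)\\&\ll\mathcal L^CXz^{-1/4}.\end{aligned}$$

Summing over all ranges gives $O(X\mathcal L^{C-B/12})$. Take $B$ large. ∎

## 4. Proof of Theorem 1

We use two standard facts.

- (Rankin–Selberg) $\sum_{m\le M}\lambda(m)^2\ll M$.
- (Shimura; Gelbart–Jacquet [GJ]) $L^{(Q)}(s,\mathrm{sym}^2f)$ is entire, polynomially bounded in vertical strips, and positive at $s=1$.

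The first fact implies

$$\sum_{m\le M}^\flat\lambda(m)^2\Big(\frac m{\varphi(m)}\Big)^2\ll M.\tag{7}$$

Indeed, for squarefree $m$ we can write $(m/\varphi(m))^2=\sum_{d\mid m}g_0(d)$, with $g_0$ multiplicative and $0\le g_0(\ell)\ll1/\ell$. So the sum is $\ll M\sum^*_d g_0(d)\lambda(d)^2/d\ll M$.

### 4.1. The approximate functional equation

Since $\epsilon=(-1)^r$, Cauchy's theorem and the functional equation give

$$\frac{F_p^{(r)}(0)}{2\,r!}=\frac1{2\pi i}\int_{(1)}F_p(s)\frac{ds}{s^{r+1}}.\tag{8}$$

For $\ell\nmid Q$ put $x=\ell^{-1/2-s}$ and

$$D_\ell(s)=\frac{1+x^2}{(1+x^2)^2-\lambda(\ell)^2x^2}=(1-x^4)\,L_\ell(1+2s,\mathrm{sym}^2f).$$

For $\ell\nmid Qp$, the Euler factor of $L(\frac12+s,f\otimes\chi_p)$ is

$$\frac1{1-\lambda(\ell)\chi_p(\ell)x+x^2}=D_\ell(s)\Big(1+\frac{\lambda(\ell)\chi_p(\ell)x}{1+x^2}\Big).$$

For $\ell=p$ the Euler factor is 1. For $\ell\mid Q$ we have $\chi_p(\ell)=(\frac\ell a)$. Hence, on $\Re s=1$,

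$$L(\tfrac12+s,f\otimes\chi_p)=\frac{D(s)}{D_p(s)}\sum_m^\flat\frac{\lambda(m)\chi_p(m)\rho_m(s)}{m^{1/2+s}},$$

where $\rho_m(s)=\prod_{\ell\mid m}(1+\ell^{-1-2s})^{-1}$ and

$$D(s)=\frac{L^{(Q)}(1+2s,\mathrm{sym}^2f)}{\zeta^{(Q)}(2+4s)}\prod_{\ell\mid Q}\sum_{j\ge0}\frac{\lambda(\ell^j)}{\ell^{j(1/2+s)}}\Big(\frac\ell a\Big)^j.$$

The function $D$ is holomorphic and polynomially bounded in $\Re s\ge-\frac18$, and $D(0)=c$. Its factors at $\ell\mid Q$ are local $L$-factors, which are positive at $s=0$ by Deligne's bound. So $c>0$.

For $\Re s\ge0$ we have $|\rho_m(s)|\le m/\varphi(m)$. By Stirling's formula,

$$\int_{(\sigma)}|\gamma(s)D(s)|\frac{1+|s|}{|s|^{r+1}}\,|ds|\ll\sigma^{-r}\qquad(0<\sigma\le1).\tag{9}$$

Define

$$V_m(y)=\frac1{2\pi i}\int_{(\sigma)}\gamma(s)D(s)\rho_m(s)\Big(\frac ym\Big)^s\frac{ds}{s^{r+1}},$$

which is independent of $\sigma>0$. On $\Re s=1$ we have $D_p(s)^{-1}=1+O(p^{-3})$. So for any $U>0$, (8) becomes

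$$\frac{F_p^{(r)}(0)}{2\,r!}=A_U(p)+B_U(p)+O(p^{-2}),\tag{10}$$

where

$$A_U(p)=\sum_{m\le U}^\flat\frac{\lambda(m)\chi_p(m)}{\sqrt m}V_m(p),\qquad B_U(p)=\sum_{m>U}^\flat\frac{\lambda(m)\chi_p(m)}{\sqrt m}V_m(p).$$

### 4.2. The remainder

**Lemma 7.** *For $\frac12\le U\le X$,*

$$\sum_{p\sim X}|B_U(p)|^2\ll X\big(\log(3X/U)\big)^{2r+1}.$$

*Proof.* The dual form of Theorem 3(b) is

$$\sum_{p\sim X}\Big|\sum_{m\le M}^*\beta_m\chi_p(m)\Big|^2\ll(M+X)\sum_m|\beta_m|^2.\tag{11}$$

In $V_m(p)$, write $(p/m)^s=(p/X)^s(X/m)^s$. For $0<\sigma\le1$, the first factor has modulus at most 2.

For the terms $U<m\le X$, take $\sigma=1/\log(3X/U)$, so that $|(X/m)^s|\le e$. By Minkowski's inequality, (9), (11) and (7), these terms have $\ell^2$-norm in $p$

$$\ll\sigma^{-r}X^{1/2}\Big(\sum^\flat_{U<m\le X}\frac{\lambda(m)^2}{m}\Big(\frac m{\varphi(m)}\Big)^2\Big)^{1/2}\ll X^{1/2}\sigma^{-r-1/2}.$$

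For the terms $m\sim2^jX$ with $j\ge0$, take $\sigma=1$. The same argument bounds their norm by $O(2^{-j}(2^jX)^{1/2})$. These bounds sum to $O(X^{1/2})$. ∎

### 4.3. The first moment

Take $U=X\mathcal L^{-B}$, with $B$ given by Proposition 6 for $A=r+1$. All sums over $p$ below are restricted to $p\sim X$ and $p\equiv a\pmod Q$.

**The term $m=1$.** Moving the contour to $\Re s=-\frac18$ gives

$$V_1(y)=\frac{c}{r!}(\log y)^r+O\big((\log y)^{r-1}\big)\qquad(y\ge2).$$

By the prime number theorem in arithmetic progressions,

$$\sum_p(\log p)V_1(p)=\frac{c}{r!\,\varphi(Q)}X\mathcal L^r+O(X\mathcal L^{r-1}).$$

**The terms $1<m\le U$.** Take $\sigma=1/\mathcal L$ in (9), and use $m/\varphi(m)\ll\mathcal L$. This gives $|V_m(y)|+X|V_m'(y)|\ll\mathcal L^{r+1}$ for $X\le y\le2X$. By partial summation and Proposition 6, these terms contribute

$$\ll\mathcal L^{r+1}\sum^\flat_{1<m\le U}\frac{\tau(m)}{\sqrt m}\Big(|\theta_m(X)|+|\theta_m(2X)|+\frac1X\int_X^{2X}|\theta_m(y)|\,dy\Big)\ll X.$$

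**The terms $m>U$.** By Cauchy–Schwarz and Lemma 7,

$$\sum_p(\log p)|B_U(p)|\ll(X\mathcal L)^{1/2}\big(X(\log\mathcal L)^{2r+1}\big)^{1/2}=X\mathcal L^{1/2}(\log\mathcal L)^{r+1/2}.$$

Inserting these three estimates into (10) proves the asymptotic formula.

### 4.4. Non-vanishing

Take $U=\frac12$ in (10), so that $A_U=0$. Lemma 7 then gives

$$\sum_p|F_p^{(r)}(0)|^2\ll X\mathcal L^{2r+1}.$$

Let $P$ be the number of primes in the sum with $F_p^{(r)}(0)\ne0$. Since $r\ge1$ and $c>0$, the first moment is $\gg X\mathcal L^r$. By Cauchy–Schwarz,

$$X^2\mathcal L^{2r}\ll P\,\mathcal L^2\cdot X\mathcal L^{2r+1}.$$

Hence $P\gg X/\mathcal L^3$. This completes the proof of Theorem 1. ∎
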